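\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\DeclareMathOperator{\tw}{\mathbf{tw}}
\DeclareMathOperator{\dagw}{\mathbf{dagw}}
\DeclareMathOperator{\kw}{\mathbf{kw}}
\DeclareMathOperator{\vis}{\mathbf{vis}}
\DeclareMathOperator{\inert}{\mathbf{inert}}
\DeclareMathOperator{\rf}{\mathbf{ref}}
\DeclareMathOperator{\Reach}{Reach}
\newcommand{\B}{\mathcal{B}}
\newcommand{\T}{\mathcal{T}}

\title{Refuges and robbers: the cost of monotonicity\\ for directed analogues of tree-width}
\author{Claude}
\date{Autonomous unpublished manuscript}

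\begin{document}
\maketitle

\begin{abstract}
Tree-width can be described by several searching games. On digraphs these games lead to different analogues, among them DAG-width and Kelly-width. Both widths are defined by \emph{monotone} strategies, in which the robber never regains lost ground. Two questions go back to their introduction: can monotonicity cost an unbounded number of cops, and do the two widths bound each other? We answer both. If $k$ cops catch a visible robber on a digraph, or an invisible inert one, then the digraph has DAG-width $O(k3^k)$. This follows from an approximate duality between DAG-width and a bramble-like obstruction which we call a refuge. In contrast, we construct digraphs of DAG-width at most $10$ and arbitrarily large Kelly-width. They disprove a conjecture of Hunter and Kreutzer, and show that no function bounds the cost of monotonicity against the inert robber.
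\end{abstract}

\section{Introduction}

A width measure is useful to an algorithm designer because it describes how to take an object apart, one small interface at a time. For undirected graphs there is little doubt that tree-width is the right such measure, since many unrelated definitions arrive at it. It is the largest of Halin's S-functions, up to a shift by one~\cite{Halin}. It also determines the number of cops needed to catch
\begin{itemize}
\item a \emph{visible} robber, who may run whenever the cops move~\cite{ST}, and
\item an \emph{inert} robber, who is invisible but runs only when disturbed~\cite{DKT}.
\end{itemize}
In both games the answer is $\tw(G)+1$, whether or not the cops are required to play monotonically. The equality of the monotone and the unrestricted numbers is central to the theory. A monotone strategy is a decomposition, while a way of escaping from unrestricted cops is an obstruction, such as a bramble.

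Bumpus and Kocsis~\cite{BK} ask how tree-width should be carried over to other structures (see also~\cite{BKMM}). Their first example of the difficulty is that of digraphs, for which there are many competing analogues. Their triangulation functor does not choose between these: if the symmetric cliques are taken as the spine, then all chordal objects are symmetric, and one recovers the tree-width of the underlying graph.

\paragraph{This paper} determines which of the four games above remain equivalent on digraphs, where the robber must follow directed paths. Let $\vis(G)$ and $\inert(G)$ be the numbers of unrestricted cops needed against the two robbers. The corresponding monotone numbers are the \emph{DAG-width} $\dagw(G)$ of Berwanger, Dawar, Hunter, Kreutzer and Obdr\v{z}\'alek~\cite{BDHKO} and the \emph{Kelly-width} $\kw(G)$ of Hunter and Kreutzer~\cite{HK}. Three questions have accompanied these parameters (see~\cite{HK,KO,KKR} and the survey~\cite{KK}).
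\begin{enumerate}[label=\textbf{(Q\arabic*)}]
\item Is $\dagw$ bounded by a function of $\vis$?
\item Is $\kw$ bounded by a function of $\inert$?
\item Is $\kw$ bounded by a function of $\dagw$?
\end{enumerate}

Kreutzer and Ordyniak~\cite{KO} showed that monotonicity does have a cost in both games. The ratios in their examples approach $4/3$ for the visible robber and equal $7/6$ for the inert one. Hunter and Kreutzer~\cite{HK} proved that $\vis\le 2\kw-1$ and $\inert\le\dagw$, and conjectured that DAG-width and Kelly-width are within a constant factor of each other.

The closest earlier work is that of Kaiser, Kreutzer and Rabinovich~\cite{KKR} (see also~\cite{AKKRS}). They introduced a weak form of monotonicity for the visible game and showed that it can be upgraded to full monotonicity at quadratic cost. From this they deduced $\dagw=O(\kw^2)$. They left (Q1) open for arbitrary strategies, and to our knowledge all three questions have remained open.

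\paragraph{Contributions.} We define the \emph{refuge number} $\rf(G)$ of a digraph by means of an obstruction, and prove the following.
\begin{enumerate}
\item \textbf{The answer to (Q1) is yes.} If $k=\rf(G)$, then each of $\vis(G)$, $\inert(G)$ and $\dagw(G)$ lies between $k+1$ and $(18k+70)\,3^k$ (Theorem~\ref{thm:main}).
\item \textbf{The answers to (Q2) and (Q3) are no.} There are digraphs with $\dagw\le10$ and $\inert\le10$ whose Kelly-width is arbitrarily large (Theorem~\ref{thm:kelly}).
\end{enumerate}
Thus three of the four games define the same classes of bounded width, and refuges are the obstructions for these classes. The fourth game defines a strictly more restrictive notion. It also follows that bounded entanglement implies bounded DAG-width (Corollary~\ref{cor:ent}). Our upper bound is exponential, and we do not know whether a polynomial one holds.

\paragraph{Outline.} Section~\ref{sec:background} recalls the games. Section~\ref{sec:refuges} introduces refuges and the dual notion of a \emph{schedule}. Section~\ref{sec:main} turns schedules into monotone strategies and proves the main theorem. Section~\ref{sec:kelly} separates Kelly-width from DAG-width, and Section~\ref{sec:questions} collects open questions.

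\section{Background}\label{sec:background}

Digraphs $G=(V,E)$ are finite and have no loops. In statements about width we assume $V\ne\emptyset$. For $A\subseteq V$, let $N(A)$ be the set of vertices outside $A$ that have an in-neighbour in $A$. We call them the \emph{guards} of $A$, and put $N[A]=A\cup N(A)$. Note that
\begin{equation}\label{eq:guards}
N(A\cup B)\subseteq N(A)\cup N(B),\qquad N(A\cap B)\subseteq N(A)\cup\bigl(A\cap N(B)\bigr).
\end{equation}
A set $A$ is \emph{closed in} $Z$ if $A\subseteq Z$ and $N(A)\cap Z=\emptyset$. For $v\in Z$, we write $\Reach_Z(v)$ for the set of vertices reachable from $v$ in $G[Z]$. A set is \emph{strong} if it is non-empty and induces a strongly connected subdigraph; single vertices are strong. For a family $\T$ of sets, let $\T|Z=\{T\cap Z:T\in\T\}$.

\subsection{Searching games}

In both games $k$ cops occupy a set $X$ of at most $k$ vertices, which is initially empty. A move replaces $X$ by another such set $X'$.

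\begin{definition}
In the \emph{visible game} the robber chooses a starting vertex, and his location $r$ is always known. When $X'$ is announced, he moves to a vertex of $\Reach_{V\setminus(X\cap X')}(r)\setminus X'$. If there is none, he is caught. The least number of cops who can force his capture is $\vis(G)$. A strategy is \emph{monotone} if, in every play, the sets $\Reach_{V\setminus X}(r)$ form a non-increasing sequence.
\end{definition}

\begin{theorem}[\cite{BDHKO}]
The DAG-width $\dagw(G)$ is the least number of cops who have a monotone winning strategy in the visible game.
\end{theorem}

\begin{definition}
In the \emph{inert game} one keeps track of a set $Z$ of \emph{contaminated} vertices, initially $V$. A move from $X$ to $X'$ replaces $Z$ by
\[\Bigl(Z\cup\bigcup_{r\in Z\cap X'}\Reach_{V\setminus(X\cap X')}(r)\Bigr)\setminus X'.\]
The least number of cops who can make $Z$ empty is $\inert(G)$. A strategy is \emph{monotone} if the sets $Z$ form a non-increasing sequence.
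\end{definition}

\subsection{Kelly-width}

Given a linear order on $V$, the \emph{view} of a vertex $v$ is the set of vertices earlier than $v$ that can be reached from $v$ by a directed path whose internal vertices are all later than $v$. Our orders are the reverses of the elimination orderings of~\cite{HK}.

\begin{theorem}[\cite{HK}]\label{thm:HK}
The following are equivalent: $\kw(G)\le K+1$; there is a monotone winning strategy for $K+1$ cops in the inert game; there is a linear order on $V$ in which every view has at most $K$ vertices.
\end{theorem}

The proofs of our two theorems use no other external results.

\section{Refuges and Schedules}\label{sec:refuges}

We begin with the obstruction. It asks that a robber confined by few guards cannot be trapped by one more cop.

\begin{definition}
Let $k\ge0$. A \emph{$k$-refuge} in $G$ is a non-empty family $\B$ of strong sets with the following property. If a set $R$ has at most $k$ guards and contains a member of $\B$, then $R\setminus\{y\}$ contains a member of $\B$ for every vertex $y$. The \emph{refuge number} $\rf(G)$ is the least $k$ such that $G$ has no $k$-refuge.
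\end{definition}

This number is finite: for $k\ge|V|$, a minimal member $R$ of $\B$ violates the condition.

\begin{proposition}\label{prop:escape}
If $G$ has a $k$-refuge, then $k+1$ cops lose both the visible game and the inert game.
\end{proposition}
\begin{proof}
Let $\B$ be a $k$-refuge. We first observe the following.
\begin{quote}
$(*)$ If $|X'|\le k+1$, $N(R)\subseteq X'$ and $R$ contains a member of $\B$, then so does $R\setminus X'$.
\end{quote}
Indeed, delete the vertices of $R\cap X'$ from $R$ one at a time. Just before $y$ is deleted, all guards of the current set lie in $X'\setminus\{y\}$, so the definition of a refuge applies.

The visible robber maintains that his location $r$ lies in a member $B$ of $\B$ disjoint from $X$. When $X'$ is announced, the set $R=\Reach_{V\setminus(X\cap X')}(r)$ contains $B$, and $N(R)\subseteq X'$. By $(*)$ he can run to a member of $\B$ disjoint from $X'$.

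In the inert game, some member $B$ of $\B$ is always contaminated. If $B\cap X'=\emptyset$, then $B$ stays contaminated. Otherwise choose $r\in B\cap X'$ and define $R$ as before. All of $R\setminus X'$ is contaminated after the move, and $(*)$ applies.
\end{proof}

\begin{example}
For a symmetric digraph, $\rf(G)=\tw(G)$. By~\cite{ST} we have $\vis(G)=\tw(G)+1$, which gives $\rf(G)\le\tw(G)$. Again by~\cite{ST}, there is a bramble of order $\tw(G)+1$, so it suffices to see that a bramble of order $k+2$ is a $k$-refuge. Suppose $R$ has at most $k$ guards and contains a member $B$. Some member $B'$ avoids $N(R)\cup\{y\}$. It is connected and touches $B$, so it lies in $R\setminus\{y\}$.
\end{example}

When there is no refuge, we obtain a list of sets in which each one is reduced to earlier ones by deleting a vertex. For the induction in the next section we allow the reduction to stop at certain \emph{target} sets.

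\begin{definition}\label{def:schedule}
Let $\T$ be a family of subsets of $V$, and let $k\ge-1$. A \emph{$k$-schedule of $G$ relative to $\T$} is a sequence $(R_1,Y_1),\dots,(R_m,Y_m)$ of pairs of subsets of $V$, with $|N(R_i)|\le k$ and $|Y_i|\le1$, such that
\begin{enumerate}[label=\textbf{(S\arabic*)}]
\item\label{S1} every strong subset of $R_i\setminus Y_i$ is contained in some $R_j$ with $j<i$, or in a member of $\T$;
\item\label{S2} every strong subset of $V$ is contained in some $R_j$, or in a member of $\T$.
\end{enumerate}
\end{definition}

A $(-1)$-schedule is necessarily the empty sequence, so one exists exactly when every strong component lies in a member of $\T$. Intersecting all the sets of a $k$-schedule with a set $Z$ gives a $k$-schedule of $G[Z]$ relative to $\T|Z$.

\begin{proposition}\label{prop:schedule}
If $G$ has no $k$-refuge, then it has a $k$-schedule relative to the empty family.
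\end{proposition}
\begin{proof}
Take a longest sequence of pairs $(R_i,Y_i)$, with the $R_i$ distinct, that satisfies the size bounds and~\ref{S1}. Let $\B$ be the family of strong sets contained in no $R_i$. Suppose that $R$ has at most $k$ guards and contains a member of $\B$. Then $R$ is not among the $R_i$. If $R\setminus\{y\}$ contained no member of $\B$, we could append $(R,\{y\})$ to the sequence. So $\B$ is either a $k$-refuge or empty. It is therefore empty, which is~\ref{S2}.
\end{proof}

The sets of a schedule need not be nested: an earlier set may contain guards of a later one. This is the source of non-monotonicity, and the next section removes it.

\section{Monotone strategies from schedules}\label{sec:main}

\subsection{The territory game}

It is convenient to use a game that is monotone by construction, and in which the robber is at least as strong as in the visible game.

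\begin{definition}
A \emph{position} of the \emph{territory game} on $G$ is a set $Q\subseteq V$. A round from $Q$ has three steps.
\begin{enumerate}
\item The cops \emph{occupy} a set $Y\subseteq Q$, possibly empty.
\item The robber chooses a vertex $v\in Q\setminus Y$. If there is none, he is caught.
\item The cops choose the next position $Q'$, which must contain $v$ and be closed in $Q\setminus Y$.
\end{enumerate}
The round \emph{uses} $|N(Q)\cup Y|$ cops. We say that $K$ cops \emph{steer $Q$ into $\T$} if $|N(Q)|\le K$ and they have a strategy, using at most $K$ cops in each round, under which every play from $Q$ reaches a capture or a position contained in a member of $\T$. The play stops there. When $Q=V$, we say that they \emph{steer $G$ into $\T$}.
\end{definition}

In every round $N(Q')\subseteq N(Q)\cup Y$. In particular, the final position of such a play has at most $K$ guards. Steering into the empty family means catching the robber.

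\begin{proposition}\label{prop:translate}
If $K$ cops steer $G$ into the empty family, then $\dagw(G)\le K$ and $\inert(G)\le K$.
\end{proposition}
\begin{proof}
In the visible game, represent a position $Q$ by cops on $N(Q)$ and the robber in $Q$. The cops move to $N(Q)\cup Y$, and the robber ends at a vertex $v\in Q\setminus Y$. They then move to the subset $N(Q')$. The set $Q'$ is disjoint from $N(Q)\cup Y$, so this second move does not enlarge the set that he can reach. Hence the strategy is monotone.

For the inert game we use the depth-first simulation of~\cite{HK}. We claim that if $Q$ occurs in the strategy and no guard of $Q$ is contaminated, then $K$ cops can change the contaminated set $Z$ into $Z\setminus Q$. We use induction on the maximum number of remaining rounds. The cops move to $N(Q)$, which changes nothing, and then to $N(Q)\cup Y$. The contamination spreads only inside $Q$, and afterwards $N(Q)\cup Y$ is clean. Now apply the induction hypothesis in turn to the positions $Q'$ that answer the vertices of $Q\setminus Y$. Their guards lie in $N(Q)\cup Y$, which stays clean, and together they cover $Q\setminus Y$.
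\end{proof}

\subsection{Sweeps}

Our first tool combines strategies along a chain of sets with few guards. The difficulty is as follows. Suppose that the robber has been steered into a target $T$ within one piece of the chain. Some guards of $T$ may lie much further down the chain. If the cops occupy them directly, the robber may run past, and the misplaced cops cannot be withdrawn. Instead, the cops continue down the chain while keeping out of $T$, and pick up the guards of $T$ as they pass them. A robber who escapes from guards as they are being placed is also the difficulty in~\cite{KKR}.

\begin{lemma}\label{lem:sweep}
Let $\T$ be a family of sets with at most $t$ guards each. Let $\emptyset=U_0\subseteq U_1\subseteq\dots\subseteq U_n=V$ be sets with at most $b$ guards each, and put $P_i=U_i\setminus N[U_{i-1}]$. If $h$ cops steer $G[P_i]$ into $\T|P_i$ for every $i$, then $h+5b+2t$ cops steer $G$ into $\T$.
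\end{lemma}
\begin{proof}
Let $K=h+5b+2t$, and call a position \emph{good} if $K$ cops steer it into $\T$. We prove two statements by induction on $j$.
\begin{itemize}
\item[$(\mathrm{I}_j)$] The position $U_j$ is good.
\item[$(\mathrm{II}_j)$] If $T\in\T$, $A\subseteq T\setminus N[U_j]$ and $|N(A\cup U_j)|\le h+3b+t$, then $A\cup U_j$ is good.
\end{itemize}
The lemma is $(\mathrm{I}_n)$. Both statements are immediate for $j=0$. Let $j\ge1$ and assume them for smaller indices.

\medskip\noindent\emph{Step 1: if $1\le i\le j$ and $|Z|\le t$, then $(P_i\setminus Z)\cup U_{i-1}$ is good.}
The cops follow their strategy on $G[P_i]$. When that strategy is at position $B$ and occupies $Y$, they are at $(B\setminus Z)\cup U_{i-1}$ and occupy $Y\setminus Z$. Every guard of this position lies in $N(U_i)\cup N(U_{i-1})\cup Z$ or is a guard of $B$ in $G[P_i]$. So each round uses at most $h+2b+t$ cops.

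No edge goes from $U_{i-1}$ to $P_i$. Hence, if the robber chooses a vertex of $U_{i-1}$, the cops may move to $U_{i-1}$, which is good by $(\mathrm{I}_{i-1})$. Otherwise they pass his choice to the strategy on $G[P_i]$ and copy its answer. If that strategy stops at a set $B$ contained in a member of $\T$, then the actual position is good by $(\mathrm{II}_{i-1})$.

\medskip\noindent\emph{Step 2: proof of $(\mathrm{I}_j)$.}
The cops occupy $U_j\cap N(U_{j-1})$, using at most $2b$ cops. What remains is $P_j\cup U_{j-1}$, which is good by Step 1.

\medskip\noindent\emph{Step 3: proof of $(\mathrm{II}_j)$.}
Put $H=T\cap U_j$, and for $0\le i\le j$ put
\[Q_i=A\cup H\cup U_i.\]
Thus $Q_j=A\cup U_j$ and $Q_0\subseteq T$. A guard of $Q_i$ that lies outside $Q_j$ is a guard of $Q_j$. A guard that lies inside $Q_j$ is outside $T\cup U_i$ and has an in-neighbour in $T\cup U_i$. Therefore
\[N(Q_i)\subseteq N(Q_j)\cup N(T)\cup N(U_i).\]
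In particular $Q_0$ is good. We show by a second induction that every $Q_i$ is good.

Let $i\ge1$. The next two rounds use only cops in the set $N(Q_j)\cup N(T)\cup N(U_i)\cup N(U_{i-1})$, which has at most $K$ vertices. Put
\[D=Q_i\setminus Q_{i-1}=U_i\setminus(U_{i-1}\cup T),\qquad Y=D\cap\bigl(N(T)\cup N(U_{i-1})\bigr).\]
The cops occupy $Y$. Since $Q_{i-1}\subseteq T\cup U_{i-1}$, the set $Q_{i-1}$ is closed in $Q_i\setminus Y$. If the robber chooses a vertex in it, the cops move to $Q_{i-1}$, which is good.

Otherwise he chooses a vertex of $D$. No edge goes from $U_j$ to $A$, so the cops may move to $Q'=(H\cup U_i)\setminus Y$. In the next round they occupy $Y'=Q'\cap(N(U_i)\cup N(U_{i-1}))$. The set $Q'\setminus Y'$ is the union of
\[S_1=(Q'\setminus Y')\cap U_i\qquad\text{and}\qquad S_2=(Q'\setminus Y')\cap Q_{i-1}.\]
Both are closed in $Q'\setminus Y'$: the first because $Q'\setminus Y'$ avoids $N(U_i)$, and the second because $Q_{i-1}$ is closed in $Q_i\setminus Y$. So it suffices to show that both are good.

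We have $S_1=(P_i\setminus Z)\cup U_{i-1}$ with $Z=D\cap N(T)$, so $S_1$ is good by Step 1. We also have $S_2=A'\cup U_{i-1}$, where
\[A'=H\setminus\bigl(N[U_{i-1}]\cup N(U_i)\bigr)\subseteq T\setminus N[U_{i-1}].\]
By~\eqref{eq:guards}, $N(H)\subseteq N(T)\cup N(U_j)$, and hence
\[N(S_2)\subseteq N(T)\cup N(U_j)\cup N(U_i)\cup N(U_{i-1}).\]
Thus $S_2$ has at most $3b+t$ guards, and it is good by $(\mathrm{II}_{i-1})$.
\end{proof}

\subsection{Markers}

A monotone strategy may leave behind cops who cannot yet be withdrawn. The next lemma finds a few vertices, whose number does not depend on how many cops were left behind, such that steering the robber away from them frees half of those cops. The proof is the usual greedy cutting of a tree. The statement is in the spirit of Kleinberg's detection sets~\cite{Kleinberg}.

\begin{lemma}\label{lem:markers}
Let $G$ be strongly connected, and let $W\subseteq V$, $r\in V$ and $k\ge0$. There is a set $M$ with $r\in M$ and $|M|\le2k+1$ such that
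\[|N(R)|\le k\ \text{ and }\ N[R]\cap M=\emptyset\quad\Longrightarrow\quad|R\cap W|\le|W|/2.\]
\end{lemma}
\begin{proof}
If $k=0$, take $M=\{r\}$. By strong connectivity, a set that has no guards and misses $r$ is empty.

Let $k\ge1$, and fix a spanning tree directed towards $r$. Process its vertices from the leaves to the root. Say that $x$ \emph{collects} $w\in W$ if the tree contains a directed path from $w$ to $x$, possibly of length zero, on which no vertex before $x$ is marked. Mark $x$ if it collects more than $|W|/(2k)$ vertices. Distinct marked vertices collect disjoint sets, so fewer than $2k$ vertices are marked. Let $M$ consist of these and $r$.

Suppose that $|N(R)|\le k$ and $N[R]\cap M=\emptyset$. For $w\in R\cap W$, follow the tree from $w$ to the first vertex $x$ outside $R$; it exists because $r\notin R$. This path lies in $N[R]$, so $x$ is an unmarked guard of $R$ that collects $w$. Hence $|R\cap W|\le k\cdot|W|/(2k)$.
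\end{proof}

\subsection{The main theorem}

We now argue by induction on the number of guards in a schedule. From a set of markers we grow a chain of sets, such that every earlier set of the schedule either avoids the markers or has a guard on the part of the chain already grown. Sets of the first kind become targets. Sets of the second kind have one guard fewer inside the next piece. The outer loop, which repeatedly halves the set of old cops, follows the pattern of the tree-width approximation of Robertson and Seymour~\cite{RS}.

Fix $t\ge0$ and define
\[g(-1)=2t,\qquad L(k)=g(k-1)+10k^2+7k+2+2t,\qquad g(k)=3L(k)+2t\qquad(k\ge0).\]

\begin{proposition}\label{prop:induction}
Let $-1\le k\le t$, and let $\T$ be a family of sets with at most $t$ guards each. If $G$ has a $k$-schedule relative to $\T$, then $g(k)$ cops steer $G$ into $\T$.
\end{proposition}
\begin{proof}
We use induction on $k$, for all $G$ and $\T$ at once.

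List the strong components as $C_1,\dots,C_n$ so that no edge goes from $C_i$ to $C_j$ when $i<j$. The sets $C_1\cup\dots\cup C_i$ have no guards. By Lemma~\ref{lem:sweep} with $b=0$, it suffices to steer each $G[C_i]$ into $\T|C_i$ with $g(k)-2t$ cops. For $k=-1$ each component is contained in a member of $\T$, so no cops are needed.

Since schedules restrict to induced subdigraphs, we may now assume that $k\ge0$ and that $G$ is strongly connected. We must steer $G$ into $\T$ with $3L$ cops, where $L=L(k)$. If $V\in\T$ there is nothing to do. Otherwise~\ref{S2} shows that $V$ occurs in the schedule. We truncate the schedule at the first occurrence, so that $R_m=V$ and $R_j\ne V$ for $j<m$.

\medskip\noindent\textbf{Claim.} \emph{Let $M\subseteq V$ with $1\le|M|\le2k+1$. Then $L$ cops steer $G$ into}
\[\T_M=\T\cup\{R_j: j<m,\ N[R_j]\cap M=\emptyset\}.\]

\noindent\emph{Proof of the claim.} For each $\mu\in M$ we define sets $U^\mu_0,\dots,U^\mu_m$, and write $F^\mu_i=N[U^\mu_i]\cup\{\mu\}$. Put $U^\mu_0=\emptyset$ and
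\[U^\mu_i=\begin{cases}\Reach_{R_i}(\mu)&\text{if }F^\mu_{i-1}\subseteq R_i,\\ U^\mu_{i-1}&\text{otherwise.}\end{cases}\]
Every vertex of $F^\mu_i$ can be reached from $\mu$ by a path inside $F^\mu_i$. So in the first case $U^\mu_i\supseteq F^\mu_{i-1}$, and the sets $U^\mu_i$ and $F^\mu_i$ grow with $i$. In the first case we also have $N(U^\mu_i)\subseteq N(R_i)$, so every $U^\mu_i$ has at most $k$ guards. Strong connectivity gives $U^\mu_m=V$.

The property that we need is
\begin{equation}\label{eq:hit}
j<m\ \text{ and }\ \mu\in N[R_j]\quad\Longrightarrow\quad N(R_j)\cap F^\mu_j\ne\emptyset.
\end{equation}
This is clear if $\mu\in N(R_j)$, so let $\mu\in R_j$. If $F^\mu_{j-1}\not\subseteq R_j$, then some path from $\mu$ inside $F^\mu_{j-1}$ leaves $R_j$, and its first vertex outside $R_j$ is the required guard. If $F^\mu_{j-1}\subseteq R_j$, then $U^\mu_j$ is a non-empty subset of $R_j\ne V$. By strong connectivity it has a guard, and this guard lies in $N(R_j)\cap F^\mu_j$. This proves~\eqref{eq:hit}.

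Let $U_i=\bigcup_{\mu\in M}U^\mu_i$. These sets form a chain from $\emptyset$ to $V$, each has at most $b=k(2k+1)$ guards, and $U_i\setminus U_{i-1}\subseteq R_i$. Fix $i\ge1$ and put
\[P_i=U_i\setminus N[U_{i-1}],\qquad Z=P_i\setminus(M\cup Y_i).\]
Consider, in their original order, the pairs
\[(R_j\cap Z,\ Y_j\cap Z)\qquad\text{with }j<i\text{ and }N[R_j]\cap M\ne\emptyset.\]
They form a $(k-1)$-schedule of $G[Z]$ relative to $\T_M|Z$, for the following reasons.
\begin{itemize}
\item The set $Z$ avoids $N[U_{i-1}]\cup M$, which contains $F^\mu_j$ for all $\mu$ and all $j<i$. By~\eqref{eq:hit}, each listed $R_j$ has a guard outside $Z$. So $R_j\cap Z$ has at most $k-1$ guards in $G[Z]$. For $k=0$ this shows that the list is empty.
\item Condition~\ref{S1} is inherited, because every omitted set $R_j$ with $j<i$ belongs to $\T_M$.
\item Condition~\ref{S2} follows from~\ref{S1} for the pair $(R_i,Y_i)$, because $Z\subseteq R_i\setminus Y_i$.
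\end{itemize}

The members of $\T_M$ have at most $t$ guards, as $k\le t$. The same holds for the members of $\T_M|Z$ in $G[Z]$. By induction, $g(k-1)$ cops steer $G[Z]$ into $\T_M|Z$. By first occupying $P_i\setminus Z$, it follows that $h=g(k-1)+2k+2$ cops steer $G[P_i]$ into $\T_M|P_i$. Lemma~\ref{lem:sweep} now proves the claim, since $h+5b+2t=L$.

\medskip
We finish by showing, by induction on $|Q|$, that $3L$ cops steer every position $Q$ with at most $2L$ guards into $\T$. Taking $Q=V$ gives the proposition.

We may assume that $Q$ contains a vertex $r$. Let $M$ be given by Lemma~\ref{lem:markers} for $W=N(Q)$ and $r$. The cops follow the strategy from the claim, intersected with $Q$: when that strategy is at position $B$ and occupies $Y$, they are at $B\cap Q$ and occupy $Y\cap Q$. These moves are legal, and by~\eqref{eq:guards} each round uses at most $L+|W|\le3L$ cops.

Unless the robber is caught, the play reaches a position $B\cap Q$, where $|N(B)|\le L$ and $B\subseteq T$ for some $T\in\T_M$. If $T\in\T$ we are done. Otherwise $T$ has at most $k$ guards and $N[T]\cap M=\emptyset$. Then $r\notin B$, so $|B\cap Q|<|Q|$. Moreover, by~\eqref{eq:guards} and the choice of $M$,
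\[|N(B\cap Q)|\le|N(B)|+|T\cap W|\le L+|W|/2\le2L.\]
So the induction hypothesis applies to $B\cap Q$.
\end{proof}

We can now prove the duality theorem.

\begin{theorem}\label{thm:main}
Let $G$ be a digraph and let $k=\rf(G)$. Then
\[k+1\le\vis(G)\le\dagw(G)\le(18k+70)\,3^k\qquad\text{and}\qquad k+1\le\inert(G)\le(18k+70)\,3^k.\]
In particular, if $c$ cops win the visible game or the inert game on $G$, monotonically or not, then $\dagw(G)\le(18c+52)\,3^{c-1}$.
\end{theorem}
\begin{proof}
The lower bounds are trivial for $k=0$. Otherwise they follow from Proposition~\ref{prop:escape}, applied to a $(k-1)$-refuge.

By Proposition~\ref{prop:schedule}, $G$ has a $k$-schedule relative to the empty family. Take $t=k$. Propositions~\ref{prop:induction} and~\ref{prop:translate} show that $\dagw(G)$ and $\inert(G)$ are at most $g(k)$. Finally, $g(j)=3g(j-1)+30j^2+21j+6+8t$, and so
\[\frac{g(k)}{3^k}\le6t+\sum_{j\ge0}\frac{30j^2+21j+6+8t}{3^j}=18t+\frac{279}{4}.\qedhere\]
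\end{proof}

Refuges also let the robber escape in other games. In the \emph{entanglement game}~\cite{BGKR} the cops start outside the digraph. In each round they either stay put or move one cop to the robber's current vertex. The robber must then move along an edge to an unoccupied vertex, and is caught if he cannot. The \emph{entanglement} is the least number of cops who can force this.

\begin{corollary}\label{cor:ent}
A digraph of entanglement $e$ has DAG-width at most $(18e+70)\,3^e$.
\end{corollary}
\begin{proof}
By Theorem~\ref{thm:main}, it suffices to show that an $e$-refuge $\B$ lets the robber evade $e$ cops. He maintains that $\Reach_{V\setminus X}(v)$ contains a member of $\B$, where $v$ is his location and $X$ is the set of occupied vertices. Suppose the cops move to $X'\subseteq X\cup\{v\}$. The set $R=\Reach_{(V\setminus X')\cup\{v\}}(v)$ contains a member of $\B$ and has at most $e$ guards. So $R\setminus\{v\}$ contains a member $B$. The robber takes the first edge of a shortest path from $v$ to $B$ in $G[R]$. The rest of this path, and $B$ itself, avoid $X'$, so the invariant is preserved.
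\end{proof}

\section{Separating Kelly-width from DAG-width}\label{sec:kelly}

Cops who see the robber can choose their guards after learning where he is. A linear order must serve all of his possible locations at once. We exploit this by giving every part of a digraph four guards of its own, arranged so that no order can place them early enough for all the parts.

\begin{definition}
Fix $K\ge1$. We define digraphs $H_0,H_1,\dots$, each with a set of vertices called its \emph{exits}. The digraph $H_0$ is a single vertex, which is its exit. The digraph $H_{d+1}$ consists of the following.
\begin{enumerate}
\item A \emph{hub} $s$ and exits $z_1,\dots,z_{K+1}$. There is an edge from each exit to $s$, and an edge from $s$ to every other vertex of $H_{d+1}$.
\item A rooted tree with its root at depth $0$ and all leaves at depth $K+1$, in which every inner node has $K+1$ children. Each node of depth $\ell\ge1$ has an edge to its parent and an edge to $z_\ell$.
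\item For each ordered pair $(x,x')$ of inner nodes, not necessarily distinct, $K+1$ disjoint copies of $H_d$. Every exit of such a copy has an edge to every child of $x$ and to every child of $x'$. We say that the copy is \emph{attached to} $(x,x')$.
\end{enumerate}
\end{definition}

Let $G_K=H_{K+1}$. By a \emph{block} of $G_K$ we mean $G_K$ itself or one of the nested copies of some $H_d$ used to build it.

\begin{proposition}\label{prop:upper}
Ten cops steer $G_K$ into the empty family.
\end{proposition}
\begin{proof}
First note that if a position $Q$ induces an acyclic digraph, then $|N(Q)|+1$ cops catch the robber from $Q$. They repeatedly occupy a source of the current position, and this source is not a guard of what remains.

For a block $C$ attached to $(x,x')$, let $\Phi(C)$ be the set of children of $x$ and $x'$. For the whole digraph let $\Phi(C)=\emptyset$. Put $Q(C)=C\cup\Phi(C)$. All edges leaving $C$ end in $\Phi(C)$, and all children of a node have the same two out-neighbours. So $Q(C)$ has at most four guards.

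We show by induction on $d$ that ten cops win from $Q(C)$ whenever $C$ is a copy of $H_d$. For $d=0$ the position is acyclic.

Let $d\ge1$. The cops occupy the hub $s$ of $C$. Let $\Lambda$ consist of the tree of $C$, the exits of $C$, and $\Phi(C)$. This set is acyclic and closed in $Q(C)\setminus\{s\}$. If the robber chooses a vertex of $\Lambda$, then six cops suffice.

Otherwise he chooses a vertex in one of the copies $C'$ of $H_{d-1}$. The cops move to $C'\cup\Lambda$, which has at most five guards, and occupy $Y=N(Q(C'))\subseteq\Lambda$. This uses at most nine cops. What remains is the union of the two closed sets $Q(C')$ and $\Lambda\setminus Y$. From the first the cops win by induction. The second is acyclic and has at most nine guards.
\end{proof}

\begin{proposition}\label{prop:lower}
In every linear order on the vertices of $G_K$, some view has more than $K$ vertices.
\end{proposition}
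\begin{proof}
Suppose that all views have at most $K$ vertices. In particular, every vertex has at most $K$ earlier out-neighbours. For a block $C$, let $e(C)$ be its latest exit. Say that $C$ \emph{sees} a vertex $u$ if
\begin{enumerate}[label=(\alph*)]
\item $u$ is earlier than every vertex of $C$, and
\item from every exit of $C$ there is a directed walk to $u$ whose internal vertices are all later than $e(C)$.
\end{enumerate}
Every vertex seen by $C$ belongs to the view of $e(C)$.

Let $C$ be a block that is a copy of $H_{d+1}$, with hub $s$ and exits $z_1,\dots,z_{K+1}$. We will find a copy $C'$ of $H_d$ in $C$ that sees $s$ and everything that $C$ sees. Starting from $G_K$ and doing this $K+1$ times produces a block that sees $K+1$ distinct hubs, which is a contradiction.

Every inner node of the tree of $C$ has a latest child. Choose the inner node $x$ whose latest child $c$ is as early as possible. Let $x_0$ be the root, and for $1\le\ell\le K+1$ let $x_\ell$ be the latest child of $x_{\ell-1}$. By the choice of $x$, none of $x_1,\dots,x_{K+1}$ is earlier than $c$.

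There are $K+1$ copies of $H_d$ attached to $(x,x_K)$, and at most $K$ vertices of $C$ are earlier than $s$. So we can choose one of these copies, $C'$, all of whose vertices are later than $s$.

The vertex $e(C')$ has all $K+1$ children of $x$ as out-neighbours. They cannot all be earlier than it, so $e(C')$ is earlier than $c$. Consequently, from every exit of $C'$ and for every $1\le\ell\le K+1$, the path
\[\text{exit}\to x_{K+1}\to x_K\to\dots\to x_\ell\to z_\ell\]
has all of its internal vertices later than $e(C')$. The view of $e(C')$ cannot contain all $K+1$ vertices $z_\ell$. Hence some $z_\ell$ is later than $e(C')$.

Extending the path to this $z_\ell$ by the edge $z_\ell\to s$ shows that $C'$ sees $s$. Now let $u$ be seen by $C$. Then $u$ is earlier than all of $C'$. Since $z_\ell$ is an exit of $C$, there is a walk from $z_\ell$ to $u$ whose internal vertices are later than $e(C)$. They are therefore later than $z_\ell$, and so later than $e(C')$. Appending this walk to the path above shows that $C'$ sees $u$.
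\end{proof}

\begin{theorem}\label{thm:kelly}
For every $K\ge1$, the digraph $G_K$ satisfies
\[\dagw(G_K)\le10,\qquad\inert(G_K)\le10,\qquad\kw(G_K)\ge K+2.\]
\end{theorem}
\begin{proof}
The upper bounds follow from Propositions~\ref{prop:upper} and~\ref{prop:translate}. The lower bound follows from Proposition~\ref{prop:lower} and Theorem~\ref{thm:HK}.
\end{proof}

Since $\inert\le\kw$, our two theorems together give the complete comparison.

\begin{corollary}
On any class of digraphs, if one of $\rf$, $\vis$, $\inert$ and $\dagw$ is bounded, then all four are. Bounded Kelly-width implies that they are bounded, and the converse fails.
\end{corollary}

\section{Further Questions}\label{sec:questions}

On undirected graphs, confidence in tree-width comes from the agreement of its many definitions. On digraphs, up to functional equivalence, most of that agreement survives for DAG-width. It is described by decompositions, by two unrestricted games and by an obstruction. The description by vertex orders is the one that is lost.

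The main remaining problem is quantitative. The best lower bound that we know on the cost of monotonicity for the visible robber is still the linear one of~\cite{KO}. Our exponential bound comes from the last step of Proposition~\ref{prop:induction}, where the cops left over from one pass are kept during the whole of the next.

\paragraph{Question.} Is $\dagw(G)$ bounded by a polynomial in $\rf(G)$? Is it bounded by a linear function?

\medskip
The digraph $G_K$ has $n=(K+1)^{O(K^2)}$ vertices, so its Kelly-width is $\Omega(\sqrt{\log n/\log\log n})$. It would be interesting to determine the largest Kelly-width of an $n$-vertex digraph of bounded DAG-width, and the least constant that can replace $10$ in Theorem~\ref{thm:kelly}.

Finally, the definition of a refuge mentions only connected subobjects, the size of a boundary, and the deletion of a point. On symmetric digraphs it returns tree-width exactly. This suggests looking for a categorical formulation of refuges, as an obstruction theory to accompany the decompositions of~\cite{BK,BKMM}.

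\end{document}
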